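\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cro}{\operatorname{cr}}

\begin{document}

\title[Rigidity without Diophantine conditions]{Global rigidity of locally Hamiltonian flows without Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global rigidity theorem for locally Hamiltonian flows on compact surfaces. It holds in every genus and on every minimal component that contains a saddle. No Diophantine condition is imposed, and the flow need not be uniquely ergodic.

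Let $Y$ be a smooth vector field whose flow is conjugate to a locally Hamiltonian flow $\psi_\R$ by a homeomorphism $\Phi$. We assume only that the zeros of $Y$ are hyperbolic, or become hyperbolic after a polar blow-up. If $\Phi$ is H\"older, then it is transversally of class $C^{1+\alpha}$. If the saddles of $\psi_\R$ are degenerate, the same is true of every continuous $\Phi$. In particular, a smooth flow with hyperbolic zeros that is H\"older conjugate to a minimal locally Hamiltonian flow with simple saddles has the same eigenvalues at its zeros and preserves a continuous area form. In the absence of saddles, H\"older conjugacies are known to be non-rigid for every Liouville rotation number.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth closed connected orientable surface $M$ with an area form $\omega$, and a smooth vector field $X$ whose flow $\psi_\R=(\psi_t)_{t\in\R}$ preserves $\omega$. The form $\imath_X\omega$ is closed, and $\psi_\R$ is called a \emph{locally Hamiltonian flow}. Smooth always means $C^\infty$.

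We work in the setting of Fr\k{a}czek and Kim \cite{FK1,FK2}. Every zero of $X$ is a center or a \emph{perfect saddle}. The latter means that in some chart the local Hamiltonian is $\Im(x+iy)^m$, where $m\geq 2$ is the \emph{multiplicity}. The saddle is \emph{simple} if $m=2$ and \emph{degenerate} otherwise. All saddle connections are assumed to be loops. The surface then splits into finitely many periodic and minimal components. Throughout, $M'$ is a minimal component that contains a saddle. This excludes only the flows without fixed points on the torus.

The cohomological equation $Xu=f$ was solved for almost every such flow by Forni \cite{Fo} and, in the presence of saddle loops and for arbitrary smooth $f$, in \cite{FK1,FK2}. A principal motivation for that theory is the nonlinear problem: \emph{if a smooth flow is conjugate to $\psi_\R$, how regular is the conjugacy, and must the second flow preserve an area form?}

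On the torus without fixed points, the answer depends on the arithmetic of the rotation number, by the work of Herman \cite{He} and Yoccoz \cite{Yo}. In higher genus, Marmi, Moussa and Yoccoz \cite{MMY} proved a local linearization theorem under a Roth-type condition. Ghazouani and Ulcigrai \cite{GU} proved global $C^1$ rigidity for almost every minimal foliation with Morse singularities in genus two. See also \cite{BT} for certain combinatorial classes, and \cite{GGY} for local results in bounded type. All of these results require a Diophantine condition.

The purpose of this article is to show that, for time-preserving conjugacies, a saddle makes Diophantine conditions unnecessary.

\subsection{Conjugacies and the main results}
Let $Y$ be a smooth vector field on a closed surface $N$, with flow $\psi'_\R$. A \emph{conjugacy} is a homeomorphism $\Phi:M\to N$ with $\Phi\circ\psi_t=\psi'_t\circ\Phi$ for all $t$. We do not assume that $Y$ is close to $X$ or that it preserves an area form.

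A zero of $Y$ is a \emph{regular saddle} in either of the following cases:
\begin{itemize}
\item it is a hyperbolic saddle, with arbitrary eigenvalues;
\item its first non-zero jet has degree $k\geq2$ and, in polar coordinates $(r,\theta)$, the field $r^{1-k}Y$ has zeros on the circle $r=0$, all of which are hyperbolic saddles.
\end{itemize}
Perfect saddles are regular. Indeed, for them $r^{2-m}X$ is a positive multiple of $r\cos(m\theta)\,\partial_r-\sin(m\theta)\,\partial_\theta$.

We say that $\Phi$ is \emph{transversally $C^{1+\alpha}$} on $M'$ if there are smooth closed transversals $I\subset M'$ and $I'\subset\Phi(M')$ such that $\Phi|_I$, followed by a short slide along orbits, is a $C^{1+\alpha}$ diffeomorphism $h:I\to I'$.

\begin{theorem}\label{thm:main1}
Let $\Phi$ be a conjugacy from $\psi_\R$ to the flow of a smooth vector field $Y$ whose zeros in $\Phi(M')$ are regular saddles. Assume that one of the following holds:
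\begin{itemize}
\item[(a)] $\Phi$ is H\"older continuous, with any exponent;
\item[(b)] all saddles in $M'$ are degenerate.
\end{itemize}
Then $\Phi$ is transversally $C^{1+\alpha}$ on $M'$ for some $\alpha>0$. The $Y$-invariant measure $\Phi_*(\omega|_{M'})$ has a positive, locally $\alpha$-H\"older density on $\Phi(M')$ away from the zeros and the saddle loops.
\end{theorem}

\begin{theorem}[simple saddles]\label{thm:main2}
In case \textup{(a)} of Theorem~\ref{thm:main1}, suppose that all saddles in $M'$ are simple. Then $X$ and $Y$ have the same eigenvalues at corresponding saddles, and the density extends to a positive continuous function on $\Phi(M')$. In particular, if $M'=M$, then $Y$ preserves a continuous area form.
\end{theorem}

The saddle is essential. For every Liouville number, Matsumoto \cite{Ma} constructed smooth circle diffeomorphisms whose conjugacy to the rotation is H\"older of every exponent less than one, and yet singular. Their suspensions violate the conclusion of Theorem~\ref{thm:main1}.

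\begin{corollary}\label{cor:main}
If, in Theorem~\ref{thm:main1}, $Y$ preserves a smooth area form $\omega'$, then $\Phi_*\omega$ is a constant multiple of $\omega'$ on $\Phi(M')$. This holds even when the flows are not uniquely ergodic.
\end{corollary}

Thus, in the area-preserving case, the two return maps are the same interval exchange up to scaling. What remains of the conjugacy problem is the linear equation \eqref{eq:coh} below, which is of the kind studied in \cite{FK2}.

\begin{remark}
We do not know whether the H\"older assumption can be dropped when $M'$ contains a simple saddle, and we do not optimize $\alpha$. The theorems concern conjugacies of flows and say nothing about mere orbit equivalences. They therefore neither contain nor follow from the theorem of \cite{GU}.
\end{remark}

\subsection{The conjugacy problem over IETs}
On a closed transversal, the return map of $\psi_\R$ is an interval exchange transformation (IET) $T$, with a roof function $\tau$ that is singular at the discontinuities. The return map $G$ of $\psi'_\R$ has power singularities of a priori arbitrary exponents, and its roof function is denoted by $\tau'$. A conjugacy gives a homeomorphism $h$ and a continuous function $v$ with
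\begin{equation}\label{eq:coh}
G\circ h=h\circ T,\qquad \tau'\circ h-\tau=v\circ T-v.
\end{equation}
The core of the article is the following statement. Its terms are defined in \S\ref{sec:IET}.

\begin{theorem}\label{thm:1D}
Let $T$ be an admissible IET, let $G$ have regular singularities, and let $\tau,\tau'$ be regular roof functions. Suppose that an increasing homeomorphism $h$ matching the singular sets, and a continuous function $v$, satisfy \eqref{eq:coh}. Suppose also that corresponding singularities of $\tau$ and $\tau'$ have the same type. If $v$ is H\"older, or if all singularities of $\tau$ are of power type, then $h$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.
\end{theorem}

\subsection{Passage times in place of renormalization}
We use neither Rauzy--Veech induction nor Lyapunov exponents. The time spent near a saddle measures the distance to its separatrix, so \eqref{eq:coh} determines the asymptotics of $h$ at each discontinuity. Distortion estimates carry this information to any point whose orbit comes near a discontinuity before it almost closes up.

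The remaining points lie in long cylinders of almost periodic orbits, which is where small divisors normally appear. The new ingredient is that the period of such orbits is a strictly convex function across the cylinder, because every saddle contributes to its second derivative with the same sign. The conjugacy nearly preserves this function, and this determines $h$ across the cylinder, however small the drift is.

Several ideas have precedents. Passage times near saddles give conjugacy invariants, as in Palis \cite{Pa}. Time data force smoothness of conjugacies of Anosov flows in \cite{FO,GRH}. Spreading differentiability from a single point goes back to Sullivan \cite{Su}. Cross-ratio estimates are standard \cite{dMvS}, and the interpolation in Lemma~\ref{lem:interp} is in the spirit of \cite{Yo}. The closest phenomenon known to us is the $C^1$ rigidity of critical circle maps for all rotation numbers \cite{KT,GMdM}. There, however, the conjugacy need not be $C^{1+\alpha}$ \cite{dFdM}.

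\subsection{Structure of the paper}
In \S\ref{sec:IET} we fix definitions and derive the asymptotics of $h$ at the discontinuities. Distortion estimates are proved in \S\ref{sec:dist}. In \S\ref{sec:disc} they are used to show that $h$ is differentiable at the discontinuities. Almost periodic orbits are treated in \S\ref{sec:cyl}, and Theorem~\ref{thm:1D} is proved in \S\ref{sec:reg}. In \S\ref{sec:last} we return to flows.

\section{Interval exchange transformations and regular singularities}\label{sec:IET}

Let $I$ be a circle and $\Sigma\subset I$ a finite non-empty set. An IET is an injective map $T:I\setminus\Sigma\to I$ which is a translation on each component of $I\setminus\Sigma$. It is \emph{admissible} if every point of $\Sigma$ has an infinite backward orbit, and every infinite forward or backward orbit is dense. In particular, $T$ has no periodic points.

Let $\F$ be the class of smooth functions $R$ on an interval $(0,z_0)$ such that, for some $b>0$, we have $(z\partial_z)^jR=O(z^b)$ for all $j\geq0$. A \emph{regular germ} has the form $z^\nu e^{c+R(z)}$ with $\nu>0$, $c\in\R$ and $R\in\F$. Regular germs form a group under composition, which contains the increasing smooth local diffeomorphisms fixing $0$. A \emph{regular roof germ} has one of the forms
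\[
-C\log z+c+R(z)\quad(C>0),\qquad\qquad z^{-a}e^{c+R(z)}\quad(a>0).
\]
We call these \emph{logarithmic type} and \emph{power type}.

Let $I'$ be a second circle and $\Sigma'=h(\Sigma)$. A smooth map $G:I'\setminus\Sigma'\to I'$ with $DG>0$ has \emph{regular singularities} if $z\mapsto|G(e\pm z)-G(e\pm0)|$ is a regular germ on each side of each $e\in\Sigma'$. A \emph{regular roof function} is smooth off the singular set and is a regular roof germ on each side of each singular point.

Until the end of \S\ref{sec:reg} we assume the hypotheses of Theorem~\ref{thm:1D}. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on these data and on the order of a derivative. They never depend on a point, a scale or the length of an orbit segment. We write
\[
d(x)=\dist(x,\Sigma),\qquad d'(y)=\dist(y,\Sigma'),\qquad B(x,t)=[x-t,x+t].
\]
Points are \emph{$t$-separated} if their mutual distances are at least $t$. Birkhoff sums over $T$ or $G$ are denoted by $S_n$.

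By the definitions, there is $a_0\geq0$ such that for all $j\geq1$,
\begin{equation}\label{eq:der}
|D^j\log DG|\lesssim (d')^{-j},\qquad |D^j\tau'|\lesssim (d')^{-j-a_0},\qquad |D^j\tau|\lesssim d^{-j-a_0}.
\end{equation}
Both types of roof germ are convex near $0$. Hence, for a large constant $C_0$, the function $\Theta=D^2\tau+C_0$ satisfies
\begin{equation}\label{eq:conv}
\begin{gathered}
\Theta\gtrsim d^{-2},\qquad |D^j\tau|\lesssim\Theta\,d^{2-j}\quad(j=3,4),\\
\Theta(x')\asymp\Theta(x)\quad\text{if } |x'-x|\leq d(x)/2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:power}
There is $\beta\in(0,1]$ such that, on each side of each $e\in\Sigma$,
\[
|h(e\pm z)-h(e)|=Az^\kappa(1+O(z^\beta))
\]
with $A,\kappa>0$ depending on $e$ and on the side. For logarithmic type, $\kappa=C/C'$, where $C,C'$ are the leading coefficients of $\tau,\tau'$.
\end{lemma}

\begin{proof}
Put $w=|h(e\pm z)-h(e)|$. For logarithmic type $v$ is H\"older, so \eqref{eq:coh} gives
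\[
-C'\log w+R'(w)=-C\log z+R(z)+\mathrm{const}+O(z^b)
\]
for some $b>0$, with $R,R'\in\F$. For power type, boundedness of $v$ gives
\[
w^{-a'}e^{c'+R'(w)}=z^{-a}e^{c+R(z)}(1+O(z^a)).
\]
Taking logarithms produces an identity of the same form, with $a,a'$ in place of $C,C'$. In both cases we first obtain $w\asymp z^\kappa$. Then $R'(w)$ is bounded by a positive power of $z$, and the claim follows.
\end{proof}

After this lemma, the only property of $v$ that we use is its boundedness.

\section{Distortion along separated orbits}\label{sec:dist}

For an interval $U\subset I$, put $m(U)=|h(U)|$. If $U$ avoids $\Sigma$, put
\[
r(U)=m(U)/\dist(h(U),\Sigma').
\]
If $V$ lies in the interior of $U$, and $U^\pm$ are the components of $U\setminus V$, put
\[
\cro(U,V)=\frac{m(U)\,m(V)}{m(U^-)\,m(U^+)}.
\]
Note that $m(V)/m(U)\leq\cro(U,V)$.

\begin{lemma}\label{lem:sums}
Let $t<1/2$, let $x_k$ be $t$-separated points with $d(x_k)\geq2t$, and let $U_k=B(x_k,t)$. Then
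\[
\sum_k r(U_k)\lesssim\log(1/t),\qquad \sum_k r(U_k)^2\lesssim1.
\]
\end{lemma}

\begin{proof}
The intervals $U_k$ have bounded overlap. Group the points according to the nearest $e\in\Sigma$, the side of $e$, and the integer $j$ with $2^{-j}\leq d(x_k)<2^{1-j}$. By Lemma~\ref{lem:power}, within a group we have
\begin{gather*}
\dist(h(U_k),\Sigma')\asymp2^{-j\kappa},\qquad \sum_k m(U_k)\lesssim2^{-j\kappa},\\
m(U_k)\lesssim2^{-j\kappa}(2^jt+2^{-j\beta}).
\end{gather*}
So a group contributes $O(1)$ to the first sum and $O(2^jt+2^{-j\beta})$ to the second. Now sum over $j$ with $2^{-j}\geq t$.
\end{proof}

\begin{proposition}\label{prop:dist}
Let $x_k=T^kx_0$ for $0\leq k\leq n$, and let $t$ be small. Suppose that $x_0,\dots,x_{n-1}$ are $t$-separated and lie at distance at least $2t$ from $\Sigma$. Put $U_k=B(x_k,t)$ and $V_k=B(x_k,u)$, where $u\leq t/2$. Assume that $\cro(U_k,V_k)\leq\eta$ for one $k\in[0,n]$, with $\eta\log(1/t)\leq1$. Then, on $h(V_0)$:
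\begin{itemize}
\item[(i)] the oscillation of $\log DG^n$ is $O(\eta\log(1/t))$;
\item[(ii)] for $j\geq1$,
\[
|D^j\log DG^n|\lesssim m(V_0)^{-j},\qquad |D^jS_n\tau'|\lesssim t^{-B_0}m(V_0)^{-j},
\]
where $B_0$ does not depend on $j$.
\end{itemize}
\end{proposition}

\begin{proof}
For $k<n$, the map $G$ sends $h(U_k)$ onto $h(U_{k+1})$ and $h(V_k)$ onto $h(V_{k+1})$. Let $a<b<c<d$ be the endpoints of $h(U_k)$ and $h(V_k)$, and put
\[
\Gamma(y,y')=\log\frac{G(y)-G(y')}{y-y'}=\log\int_0^1DG(y+\theta(y'-y))\,d\theta .
\]
Then
\[
\log\frac{\cro(U_{k+1},V_{k+1})}{\cro(U_k,V_k)}=-\int_a^c\!\!\int_b^d\partial_y\partial_{y'}\Gamma\,dy'\,dy .
\]
We have $r(U_k)\lesssim1$, so \eqref{eq:der} bounds the integrand by a constant times $\dist(h(U_k),\Sigma')^{-2}$. The integral is therefore $O(r(U_k)^2)$. By Lemma~\ref{lem:sums}, $\cro(U_k,V_k)\lesssim\eta$ for all $k\leq n$. Hence $r(V_k)\lesssim\eta\,r(U_k)$, and
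\[
\sum_{k<n}r(V_k)\lesssim\eta\log(1/t)\leq1.
\]
By \eqref{eq:der}, the oscillation of $\log DG$ on $h(V_k)$ is $O(r(V_k))$. This gives (i).

For (ii), rescale each $h(V_k)$ affinely to $[0,1]$. Then $G$ becomes a diffeomorphism $G_k$ of $[0,1]$ with $|D^j\log DG_k|\lesssim r(V_k)$ for $j\geq1$. The compositions $F_k=G_{k-1}\circ\dots\circ G_0$ satisfy $DF_k\asymp1$ and
\[
\log DF_k=\sum_{i<k}(\log DG_i)\circ F_i .
\]
By induction on $j$, the derivatives $D^j\log DF_k$ are bounded uniformly in $k$. Finally, by Lemma~\ref{lem:power}, $\dist(h(V_k),\Sigma')$ is at least a fixed power of $t$. So the derivatives of the rescaled $\tau'$ on the $k$-th interval are $O(t^{-B_0}r(V_k))$. Composing with $F_k$ and summing proves the last estimate.
\end{proof}

\section{Differentiability at the discontinuities}\label{sec:disc}

\begin{proposition}\label{prop:diff}
All exponents $\kappa$ in Lemma~\ref{lem:power} equal $1$. Moreover, for every $e\in\Sigma$ there is $A_e>0$ such that, on both sides of $e$,
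\begin{equation}\label{eq:lin}
h(x)-h(e)=A_e(x-e)+O(|x-e|^{1+\beta}).
\end{equation}
\end{proposition}

\begin{proof}
Let $e_k=T^{-k}e$. This orbit is dense and avoids $\Sigma$ for $k\geq1$. So there are infinitely many $n$ with
\[
\rho:=d(e_n)=\min_{1\leq k\leq n}d(e_k),
\]
and $\rho\to0$ along them.

For such $n$, the points $e_1,\dots,e_n$ are $\rho$-separated. Indeed, suppose that $|e_i-e_j|<\rho$ with $1\leq i<j\leq n$. The map $T^i$ is a translation on the open $\rho$-neighbourhood of $e_i$. Hence $|e-e_{j-i}|<\rho$, which contradicts the choice of $n$.

Apply Proposition~\ref{prop:dist} with $x_0=e_n$, $t=\rho/2$ and $u=\rho^{1+\beta/2}$. Lemma~\ref{lem:power}, at the point of $\Sigma$ nearest to $x_0$, gives
\[
m(J)=A\kappa\rho^{\kappa-1}\big(|J|+O(\rho^{1+\beta})\big)\quad\text{for intervals }J\subset V_0 .
\]
It also shows that both components of $U_0\setminus V_0$ have $m$-measure comparable to $\rho^\kappa$. Thus $\cro(U_0,V_0)\lesssim\rho^{\beta/2}$, and the oscillation of $\log DG^n$ on $h(V_0)$ tends to zero.

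Now $V_n=B(e,u)$. It follows that
\[
\frac{m(J_1)}{m(J_2)}=(1+o(1))\frac{|J_1|}{|J_2|}
\]
for all intervals $J_1,J_2\subset B(e,u)$ of length at least $u/2$. Taking $[e,e+u]$ and $[e,e+u/2]$ shows that $\kappa=1$ on the right of $e$. The left side is treated in the same way. Taking $[e,e+u]$ and $[e-u,e]$ shows that the two constants $A$ agree.
\end{proof}

\section{Almost periodic orbits}\label{sec:cyl}

Fix the exponents
\[
\gamma=\beta/4,\qquad \vep=\gamma/50,\qquad \alpha=\gamma/4 .
\]
In this section $\rho$ is smaller than a suitable constant, and $o(1)$ refers to $\rho\to0$.

\begin{definition}
Let $e\in\Sigma$. The point $x=e+\rho$ is \emph{almost periodic} with period $q$ and drift $s$ if
\begin{itemize}
\item the points $T^kx$, $0\leq k<q$, are $\rho/4$-separated and lie at distance at least $\rho/2$ from $\Sigma$;
\item $T^qx=x+s$ with $0<|s|\leq\rho^{1+\vep}$.
\end{itemize}
\end{definition}

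\subsection{The return map and the period function}
Let $x$ be almost periodic. Centre the coordinate on $I$ at $x$. Centre the coordinate on $I'$ at $h(x)$ and divide it by $A_e$. Lengths on $I'$ are now measured in this coordinate. By \eqref{eq:lin},
\begin{equation}\label{eq:id}
h(z)=z+O(\rho^{1+\beta})\quad\text{for }|z|\leq\rho .
\end{equation}
Put
\begin{gather*}
u=\rho^{1+\vep},\qquad \ell=\rho^{1+2\vep},\qquad g=G^q,\qquad \xi=g-\mathrm{id},\\
p=S_q\tau,\qquad P=S_q\tau',\qquad f=P\circ h-p .
\end{gather*}
For $|z|\leq\rho/8$, equation \eqref{eq:coh} gives
\begin{equation}\label{eq:cyl}
g(h(z))=h(z+s),\qquad f(z)=v(z+s)-v(z).
\end{equation}

Apply Proposition~\ref{prop:dist} with radii $\rho/8$ and $2u$. By \eqref{eq:id}, we may take $\eta\asymp\rho^\vep$, and both $h([-2u,2u])$ and its image under $g$ have length comparable to $u$. Also $q\lesssim1/\rho$. Together with \eqref{eq:der}, this yields a constant $B>0$ such that on $[-u,u]$, for all $j\geq1$,
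\begin{equation}\label{eq:bounds}
|D^jg|\lesssim u^{1-j},\qquad |D^jP|+|D^jp|\lesssim\rho^{-B}u^{-j}.
\end{equation}
We fix $K=B+22$.

Next, $p''(z)=\sum_{k<q}\Theta(T^kx+z)-C_0q$. All terms of the sum are positive, the first is $\gtrsim\rho^{-2}$, and $q\lesssim1/\rho$. So \eqref{eq:conv} shows that $\mu:=p''(0)$ satisfies
\begin{equation}\label{eq:p}
\mu\gtrsim\rho^{-2},\qquad p''\asymp\mu,\qquad |D^jp|\lesssim\mu\rho^{2-j}\quad(j=3,4)
\end{equation}
on $[-\rho/8,\rho/8]$. In particular, $p''=\mu(1+o(1))$ on $[-\ell,\ell]$.

We say that $h$ is \emph{$\lambda$-regular} on an interval $J$ if $|J'|/2\leq m(J')\leq2|J'|$ for all intervals $J'\subset J$ with $|J'|\geq\lambda$.

\begin{lemma}\label{lem:interp}
Fix $k\geq3$. Let $\lambda\geq|s|$, and let $J\subset[-u/2,u/2]$ be an interval of length $2k\lambda$ on which $h$ is $\lambda$-regular. Then, on $h(J)$,
\[
|D^j\xi|\lesssim_k\lambda^{-j}\big(|s|+u(\lambda/u)^k\big),\qquad j=0,1,2.
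\]
\end{lemma}

\begin{proof}
Cut $J$ into $2k$ pieces of length $\lambda$. Each piece contains $\lfloor\lambda/|s|\rfloor$ intervals of length $|s|$ with disjoint interiors, and one of them has $m$-measure at most $4|s|$. By \eqref{eq:cyl}, the image of the piece contains a point where $|\xi|\leq4|s|$.

Using alternate pieces, we get $k$ such points. They are $\lambda/2$-separated and lie in $h(J)$, which has length at most $4k\lambda$. The Lagrange polynomial of $\xi$ at these points has $j$-th derivative $O(|s|\lambda^{-j})$ on $h(J)$. The remainder has $k$ zeros, so by \eqref{eq:bounds} its $j$-th derivative is $O(\lambda^{k-j}u^{1-k})$.
\end{proof}

\subsection{Very small drift}
The next lemma is the substitute for a Diophantine condition.

\begin{lemma}\label{lem:liou}
Suppose that $|s|\leq\rho^{8K}$. Then there is a $C^2$ function $\varphi$ on $[-\ell/400,\ell/400]$ such that
\[
|D\varphi-1|\leq\tfrac1{10},\qquad |D^2\varphi|\lesssim1/\ell,\qquad |h-\varphi|\leq|s|^{2/K}.
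\]
\end{lemma}

\begin{proof}
\textbf{Step 1: regularity of $h$ makes $f$ small.} We claim that there is a constant $C_1$ with the following property. If $|s|^{1/K}\leq\lambda\leq\rho^{1+\beta/2}$, $r\leq2\ell$, and $h$ is $\lambda$-regular on $[-r-C_1\lambda,r+C_1\lambda]$, then
\begin{equation}\label{eq:fsmall}
|f|\leq\lambda^8\quad\text{on }[-r,r].
\end{equation}

We have $\lambda/u\leq\lambda^{\beta/6}$. Take $k\geq6K/\beta$ and $C_1=2k+1$. Lemma~\ref{lem:interp} gives $|\xi|\lesssim\lambda^K$ on $h([-r-\lambda,r+\lambda])$. By \eqref{eq:bounds}, $P$ and $p$ have Lipschitz constants $O(\lambda^{-B-2})$. Hence
\[
|f(z+s)-f(z)|\lesssim\lambda^{20}\quad\text{for }|z|\leq r+\lambda .
\]
Let $n=\lfloor\lambda^{-9}\rfloor$, so that $n|s|\leq\lambda$. For $|z|\leq r$, summing the second identity of \eqref{eq:cyl} over $z,z+s,\dots,z+(n-1)s$ gives
\[
nf(z)=v(z+ns)-v(z)+O(n^2\lambda^{20})=O(1).
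\]
This proves \eqref{eq:fsmall}.

\medskip
\textbf{Step 2: $P$ is close to $p$.} Put $L=|p'(0)|+\mu\rho$. Then $L\gtrsim1/\rho$, and $|p'|\lesssim L$ on $[-\rho/8,\rho/8]$. By \eqref{eq:id}, Step 1 applies with $\lambda=\rho^{1+\beta/2}$ and $r=2\ell$. So, for $y=h(z)\in[-\ell,\ell]$,
\[
|P(y)-p(y)|\leq|f(z)|+|p(z)-p(h(z))|\lesssim L\rho^{1+\beta}.
\]
For $j<k$, the interpolation inequality on $[-\ell,\ell]$ reads
\[
\sup|D^jF|\lesssim_k\ell^{-j}\big(\sup|F|+\ell^k\sup|D^kF|\big).
\]
Apply it to $F=P-p$, with $k$ so large that $\rho^{-B}(\ell/u)^k\leq\rho$. Since $8\vep<\beta/2$, we obtain on $[-\ell,\ell]$
\begin{equation}\label{eq:close}
|D^j(P-p)|\lesssim L\rho^{1-j+\beta/2},\qquad0\leq j\leq4.
\end{equation}

\medskip
\textbf{Step 3: construction of $\varphi$.} We find $r_0\in\{\ell/400,\ell/4\}$ and a function $\varphi$ on $[-2r_0,2r_0]$ with $D\varphi=1+o(1)$ and $|D^2\varphi|\lesssim1/\ell$, such that for $r_0\leq r\leq2r_0$ and $\zeta\leq1$,
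\begin{equation}\label{eq:stab}
|f|\leq\zeta\text{ on }[-r,r]\quad\Longrightarrow\quad|h-\varphi|\lesssim\sqrt\zeta\text{ on }[-r,r].
\end{equation}

\emph{Case 1: $|p'(0)|\geq\mu\ell/10$.} Then $|p'(0)|\gtrsim1$ and $L\lesssim|p'(0)|\rho^{-2\vep}$. By \eqref{eq:p} and \eqref{eq:close}, on $[-\ell/100,\ell/100]$ we have
\begin{gather*}
|p'-p'(0)|\leq|p'(0)|/9,\qquad |p''|+|P''|\lesssim|p'(0)|/\ell,\\
P-p=o(|p'(0)|\ell),\qquad P'-p'=o(|p'(0)|).
\end{gather*}
So $\varphi=P^{-1}\circ p$ is defined on $[-\ell/200,\ell/200]$ and satisfies $\varphi=\mathrm{id}+o(\ell)$. It has the required derivatives, and $|h-\varphi|\lesssim|f|$. Take $r_0=\ell/400$.

\emph{Case 2: $|p'(0)|<\mu\ell/10$.} Then $L\lesssim\mu\rho$, and $p$ has its minimum at a point $z_*$ with $|z_*|\leq\ell/9$. By \eqref{eq:close}, on $[-\ell,\ell]$ we have
\[
P''=\mu(1+o(1)),\qquad |D^jP|\lesssim\mu\rho^{2-j}\quad(j=3,4).
\]
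Moreover, $P$ has its minimum at a point $y_*=z_*+o(\ell)$. Define increasing functions $a,b$ on $[-\ell,\ell]$ by
\[
p-p(z_*)=\mu a^2/2,\qquad P-P(y_*)=\mu b^2/2 .
\]
Explicitly,
\[
a(z)=(z-z_*)\Big(\frac2\mu\int_0^1(1-\theta)\,p''(z_*+\theta(z-z_*))\,d\theta\Big)^{1/2},
\]
and similarly for $b$. Thus $a',b'=1+o(1)$ and $|a''|,|b''|\lesssim1/\rho$. Take $\varphi=b^{-1}\circ a$ on $[-\ell/2,\ell/2]$, and $r_0=\ell/4$.

Suppose that $|f|\leq\zeta$ on $[-r,r]$. This interval contains both $z_*$ and $z^*:=h^{-1}(y_*)$. Hence
\[
P(y_*)\leq P(h(z_*))\leq p(z_*)+\zeta,\qquad p(z_*)\leq p(z^*)\leq P(y_*)+\zeta .
\]
As $\mu\geq1$, it follows that $|(b\circ h)^2-a^2|\leq4\zeta$ on $[-r,r]$. Where $b\circ h$ and $a$ have the same sign, this gives $|b\circ h-a|\leq2\sqrt\zeta$. They have opposite signs only between $z_*$ and $z^*$. There, by monotonicity,
\[
|a|\leq|a(z^*)|\leq2\sqrt\zeta,\qquad |b\circ h|\leq|b(h(z_*))|\leq2\sqrt\zeta .
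\]
This proves \eqref{eq:stab}.

\medskip
\textbf{Step 4: iteration.} Suppose that $|s|^{1/K}\leq\lambda\leq\rho^{1+\beta/2}$ and that $h$ is $\lambda$-regular on $B(0,r_0+2C_1\lambda)$. By \eqref{eq:fsmall} and \eqref{eq:stab},
\[
|h-\varphi|\lesssim\lambda^4\quad\text{on }B(0,r_0+C_1\lambda).
\]
Therefore $h$ is $(\lambda/2)$-regular on $B(0,r_0+2C_1\lambda/2)$. The function $\varphi$ and the constants do not depend on $\lambda$. By \eqref{eq:id}, we can start at $\lambda=\rho^{1+\beta/2}$ and halve $\lambda$ until $\lambda<2|s|^{1/K}$. The last step gives $|h-\varphi|\lesssim|s|^{4/K}$ on $[-r_0,r_0]$, which proves the lemma.
\end{proof}

\subsection{Regularity across a cylinder}
For small $\delta>0$, put
\[
\Delta=\delta^{1-\gamma},\qquad t=\delta^{1-\gamma/2}.
\]
We say that $h$ is \emph{$\delta$-affine} on an interval if there is $\Lambda>0$ such that $m(J)=\Lambda|J|(1+O(\delta^\alpha))$ for all its subintervals $J$ with $|J|\geq\delta$. Since $\Delta^{1+\beta}\leq\delta^{1+\beta/2}$, formula \eqref{eq:lin} shows that
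\begin{equation}\label{eq:near}
h\text{ is $\delta$-affine on }B(x,t)\text{ whenever }d(x)\leq\Delta .
\end{equation}

\begin{proposition}\label{prop:cyl}
Let $\rho_0>\Delta$ be small, and let $0<|s|<t$. Suppose that $e+\rho$ is almost periodic with the same period $q$ and drift $s$ for every $\rho\in[\Delta/2,\rho_0]$. Then $h$ is $\delta$-affine on $B(e+\rho_0,t)$.
\end{proposition}

\begin{proof}
\textbf{Case 1: $|s|\leq\delta^{8K}$.} Lemma~\ref{lem:liou} applies with $\rho=\rho_0$. We have $t/\ell\leq\delta^{\gamma/2-2\vep}\leq\delta^\alpha$. So on $[-t,t]$ the derivative of $\varphi$ varies by $O(\delta^\alpha)$, while $|h-\varphi|\leq\delta^{16}$. This gives the claim.

\medskip
\textbf{Case 2: $|s|>\delta^{8K}$.} Fix an integer $k\geq160K/\gamma$. For $\rho\in[\Delta/2,\rho_0]$, use the coordinates centred at $e+\rho$ and put
\[
\lambda=\rho^{1+3\vep}|s|^{1/k}.
\]
We check that $h$ is $\lambda$-regular on $[-k\lambda,k\lambda]$. If $|s|>\rho^{8K}$, then $\lambda\geq\rho^{1+3\vep+\gamma/20}\geq\rho^{1+\beta/2}$, and \eqref{eq:id} suffices. If $|s|\leq\rho^{8K}$, then $\lambda\geq|s|^{1/(4K)+1/k}\geq|s|^{1/K}$ and $k\lambda\leq\ell/400$, so Lemma~\ref{lem:liou} applies.

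Furthermore, $\lambda\gtrsim\delta^{1-\gamma+3\vep+\gamma/20}$. Hence $|s|<t$ and $t/\lambda\to0$ uniformly as $\delta\to0$. Also $u(\lambda/u)^k\leq|s|$. Lemma~\ref{lem:interp} therefore gives, on $h([-k\lambda,k\lambda])$,
\[
|\xi|\lesssim|s|,\qquad |Dg-1|\leq\tfrac12,\qquad |D^2g|\lesssim|s|/\lambda^2 .
\]
The first bound and \eqref{eq:cyl} imply $m([-t,t])\lesssim t$. Thus $g$ maps $h(B(e+\rho,t))$ onto $h(B(e+\rho+s,t))$, and the oscillation of $\log Dg$ on that interval is $O(t|s|/\lambda^2)$.

Let $\rho$ run through $\rho_0,\rho_0-|s|,\rho_0-2|s|,\dots$, stopping at the first value $\rho_1\leq\Delta$. Consecutive intervals $h(B(e+\rho,t))$ are related by $g$ or $g^{-1}$. The total oscillation of the logarithm of the derivative is at most a constant times
\[
t|s|^{-2/k}\sum_\rho|s|\rho^{-2-6\vep}\lesssim t\,\delta^{-\gamma/10}\Delta^{-1-6\vep}\leq\delta^{\gamma/2-\gamma/10-6\vep}\leq\delta^\alpha .
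\]
By \eqref{eq:near}, $h$ is $\delta$-affine on $B(e+\rho_1,t)$. So it is $\delta$-affine on $B(e+\rho_0,t)$ as well.
\end{proof}

\section{Regularity of conjugacies over IETs}\label{sec:reg}

We keep the notation $\Delta=\delta^{1-\gamma}$ and $t=\delta^{1-\gamma/2}$.

\begin{lemma}\label{lem:stop}
For all small $\delta$ and all $x_0\in I$, there is $l\geq0$ such that the orbit $x_k=T^kx_0$ has the following properties:
\begin{itemize}
\item $x_0,\dots,x_{l-1}$ are $t$-separated and lie at distance more than $\Delta$ from $\Sigma$;
\item $h$ is $\delta$-affine on $B(x_l,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $T$ is admissible, there is a first $n\geq0$ with $d(x_n)\leq\Delta$. If $x_0,\dots,x_{n-1}$ are $t$-separated, take $l=n$ and use \eqref{eq:near}.

Otherwise, let $j<n$ be the first index such that $|x_j-x_i|<t$ for some $i<j$. Put $q=j-i$ and $s=x_j-x_i$, so that $0<|s|<t$. Choose $l\in[i,j)$ minimizing $d(x_l)$, and put $\rho_0=d(x_l)>\Delta$. The first property holds for this $l$.

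We claim that $x_i,\dots,x_{j-1}$ are $\rho_0/2$-separated. Denote these points by $y_0,\dots,y_{q-1}$, with indices taken modulo $q$. Then $Ty_k=y_{k+1}$, except that $Ty_{q-1}=y_0+s$. Suppose that $s'=y_b-y_a$ satisfies $|s'|<\rho_0/2$, where $0\leq a<b<q$. By the choice of $j$, we have $|s'|\geq t>|s|$.

The map $T$ is a translation on the open $\rho_0$-neighbourhood of each $y_k$. Following the pair $(y_a,y_b)$ once around the cycle, we get
\[
y_{k+b-a}-y_k\in\{s',\,s'-s\}\quad\text{for every }k\in\Z/q\Z .
\]
Both numbers have the sign of $s'$, and both have absolute value less than $\rho_0$. The periodic sequence $y_0,y_{b-a},y_{2(b-a)},\dots$ therefore moves in one direction, and so goes around the whole circle in steps shorter than $\rho_0$. One of its terms is then within $\rho_0/2$ of $\Sigma$. This contradicts the definition of $\rho_0$ and proves the claim.

In particular, $\rho_0\lesssim1/q$. For bounded $q$, the displacement $T^qx-x$ takes only finitely many values, all non-zero. Hence $q\to\infty$ and $\rho_0\to0$ uniformly as $\delta\to0$.

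Reversing both orientations if necessary, write $x_l=e+\rho_0$ with $e\in\Sigma$. Each point $T^kx_l$, $0\leq k<q$, equals the corresponding point of the cycle $(y_k)$ or its translate by $s$. Moreover, $T^qx_l=x_l+s$. So the points $T^kx_l$ are $(\rho_0/2-|s|)$-separated and lie at distance at least $\rho_0-|s|$ from $\Sigma$.

For $\rho\in[\Delta/2,\rho_0]$, the first $q$ iterates of $e+\rho$ are obtained from those of $x_l$ by the shift $\rho-\rho_0$. They are thus at distance at least $\rho-|s|\geq\rho/2$ from $\Sigma$. Also $|s|<t\leq\rho^{1+\vep}$. Hence $e+\rho$ is almost periodic with period $q$ and drift $s$, and Proposition~\ref{prop:cyl} gives the second property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1D}]
Given $x_0$ and a small $\delta$, take $l$ from Lemma~\ref{lem:stop}. Then
\[
\cro(B(x_l,t),B(x_l,\delta))\lesssim\delta/t=\delta^{\gamma/2}.
\]
By Proposition~\ref{prop:dist}(i), the oscillation of $\log DG^l$ on $h(B(x_0,\delta))$ is $O(\delta^{\gamma/2}\log(1/\delta))=O(\delta^\alpha)$. Since $h$ is $\delta$-affine on $B(x_l,t)$, we conclude that, uniformly in $x_0$,
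\begin{equation}\label{eq:sym}
\frac{m([x_0,x_0+\delta])}{m([x_0-\delta,x_0])}=1+O(\delta^\alpha).
\end{equation}

The rest is a classical argument, cf.\ \cite{Ca}. Put $w_\delta(x)=\log(m([x,x+\delta])/\delta)$. By \eqref{eq:sym},
\[
w_{\delta/2}-w_\delta=O(\delta^\alpha),\qquad w_\delta(x)-w_\delta(x-\delta)=O(\delta^\alpha).
\]
The first estimate shows that $w_{2^{-n}\delta}$ converges uniformly as $n\to\infty$. So $h$ is $C^1$, $Dh>0$, and $\log Dh=w_\delta+O(\delta^\alpha)$. The second estimate then shows that $\log Dh$ is $\alpha$-H\"older.
\end{proof}

\section{Proofs of the main theorems}\label{sec:last}

\subsection{Passage near a regular saddle}
Expansions of the following kind are classical for hyperbolic saddles, see \cite{MV} and the references there. We include a proof that covers the degenerate case too. From now on, $t$ denotes time.

\begin{lemma}\label{lem:dulac}
The transition map through a sector of a regular saddle is a regular germ, and the transition time is a regular roof germ. For a hyperbolic saddle with eigenvalues $\lambda_u>0>-\lambda_s$, the exponent of the map is $\lambda_s/\lambda_u$, and the time has logarithmic type with $C=1/\lambda_u$. For a non-hyperbolic regular saddle, the time has power type.
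\end{lemma}

\begin{proof}
We first consider a field $y^p(xa\,\partial_x-yb\,\partial_y)$ on a quadrant, where $p\geq0$ and $a,b$ are smooth and positive. Its orbits satisfy $dy/dx=-(y/x)\,b/a$. Put $\nu=(b/a)(0,0)$. Smooth changes of $x$ and of $y$ separately make $b/a$ equal to $\nu$ on both axes, so that $b/a=\nu+xyQ(x,y)$ with $Q$ smooth. After rescaling, $|xyQ|\leq\nu/2$ on $[0,1]^2$.

Parametrize the orbit of $(z,1)$ by
\[
x=ze^\theta,\qquad y=e^{-\nu\theta+W(\theta,z)},\qquad0\leq\theta\leq-\log z .
\]
Then $\partial_\theta W=-xyQ(x,y)$ and $W(0,z)=0$. Hence $y\leq e^{-\nu\theta/2}$ and $xy\leq z^{b_0}$, where $b_0=\min\{1,\nu/2\}$. Differentiating the equation and using Gronwall's inequality, we find that $W$ and all its derivatives in $(\theta,\log z)$ are $O(z^{b_0/2})$. The orbit therefore reaches $x=1$ at $y=z^\nu e^{R(z)}$ with $R\in\F$.

The transition time is $\int_0^{-\log z}y^{-p}F(x,y)\,d\theta$, where $F=1/a$ in the new coordinates. If $p=0$, write
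\[
F=F(0,0)+xF_1(x)+yF_2(y)+xyF_3(x,y).
\]
The first term contributes $-F(0,0)\log z$. Each of the others contributes a constant plus an element of $\F$. If $p>0$, the time equals
\[
z^{-p\nu}\int_z^1x^{p\nu-1}e^{-pW}F(x,y)\,dx=z^{-p\nu}\Big(\int_0^1x^{p\nu-1}F(x,0)\,dx+R(z)\Big)
\]
with $R\in\F$. As a function of the exit coordinate $y$, it has the form $y^{-p}e^{c+R(y)}$.

A hyperbolic saddle is the case $p=0$, after its smooth invariant curves are straightened. Changing the transversals only composes the map with smooth diffeomorphisms and adds smooth functions to the time.

If the first jet has degree $k\geq2$, blow up the saddle. A sector then consists of a corner as above with $p=k-1$, a regular arc of the circle $r=0$, and a time-reversed corner. Each of the three transitions is a regular germ. Each of the three times has the form $r^{-p}e^{c+R(r)}$, where $r$ is the radial coordinate on a section between the corners. Their sum is therefore of power type.
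\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The standard construction of a closed transversal near a segment of a recurrent orbit (see \cite{NZ}) gives a smooth closed transversal $I\subset M'$ that avoids the saddle loops. Use $\imath_X\omega$ to define the length coordinate $x$ on $I$. Let $\Sigma$ be the set of last intersections of the incoming separatrices with $I$. The return map $T$ is an IET. It is admissible, because $M'$ is minimal and no saddle connection meets $I$.

An orbit starting close to a point of $\Sigma$, on a given side, passes through a fixed finite sequence of sectors of one saddle, joined by loops, and then returns to $I$. By Lemma~\ref{lem:dulac}, the return time $\tau$ is a regular roof function. It has logarithmic type at simple saddles and power type at degenerate ones.

The curve $\Phi(I)$ need not be smooth, so we replace it. On a collar of $\Phi(I)$, define a continuous function by $\vartheta(\Phi(\psi_tx))=t$ for $x\in I$ and small $|t|$. In a flow box for $Y$, it is the time coordinate plus a continuous function of the transverse coordinate. Approximate the latter uniformly by a smooth function. This gives local smooth approximations $\vartheta_i$ with $Y\vartheta_i=1$. For a fixed partition of unity $(\chi_i)$, the function $\tilde\vartheta=\sum_i\chi_i\vartheta_i$ satisfies
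\[
Y\tilde\vartheta=1+\sum_i(Y\chi_i)(\vartheta_i-\vartheta)>\tfrac12
\]
on a smaller collar, provided the approximation is good enough. So $I'=\{\tilde\vartheta=0\}$ is a smooth closed transversal that meets each orbit segment of this collar exactly once.

Define $h(x)=\psi'_{v(x)}(\Phi(x))\in I'$, where $v(x)$ is the sliding time. Both $h$ and $v$ are compositions of $\Phi|_I$ with smooth maps. They are therefore continuous, and H\"older in case (a). Orient $I'$ so that $h$ is increasing. The return map $G$ and return time $\tau'$ of $\psi'_\R$ satisfy \eqref{eq:coh}. Since $\Phi$ matches separatrices and sectors, Lemma~\ref{lem:dulac} shows that $G$ has regular singularities and that $\tau'$ is a regular roof function.

It remains to compare types. A degenerate saddle has at least six separatrices, so its image is not hyperbolic, and both roof germs have power type. A simple saddle occurs only in case (a). If its image were not hyperbolic, \eqref{eq:coh} would give $|h(e\pm z)-h(e)|\asymp|\log z|^{-1/a'}$ for some $a'>0$. This contradicts the H\"older continuity of $h$. So both germs have logarithmic type.

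By Theorem~\ref{thm:1D}, $h$ is a $C^{1+\alpha}$ diffeomorphism. In the local coordinates $(x,t)\mapsto\psi_tx$, the area measure is $dx\,dt$, and
\[
\Phi(\psi_tx)=\psi'_{t-v(x)}(h(x)).
\]
Thus, in the local coordinates $(y,t)\mapsto\psi'_ty$ with $y\in I'$, the measure $\Phi_*\omega$ equals $D(h^{-1})(y)\,dy\,dt$. These charts cover $\Phi(M')$ apart from the zeros and the loops, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\sigma\in M'$ be a simple saddle with eigenvalues $\pm\lambda$. We have seen that $\Phi(\sigma)$ is hyperbolic. Denote its eigenvalues by $\lambda_u$ and $-\lambda_s$. Choose a side of a point of $\Sigma$ whose orbits pass near $\sigma$, say $j$ times, before returning.

The corresponding germ of $G$ has exponent $(\lambda_s/\lambda_u)^j$. As $G=h\circ T\circ h^{-1}$ with $h$ a $C^1$ diffeomorphism, this exponent is $1$, so $\lambda_s=\lambda_u$. The leading coefficients of the roof germs are then $C=j/\lambda$ and $C'=j/\lambda_u$. By Lemma~\ref{lem:power} and Proposition~\ref{prop:diff}, $C=C'$. Hence $\lambda_u=\lambda_s=\lambda$.

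Let $\varrho$ be the density of $\Phi_*\omega$ with respect to a smooth area form on $N$. Invariance gives
\[
\varrho(\psi'_ty)=\varrho(y)\exp\Big(-\int_0^t\operatorname{div}Y(\psi'_\theta y)\,d\theta\Big),
\]
and $\operatorname{div}Y$ vanishes at each saddle in $\Phi(M')$. During a passage near a hyperbolic saddle, the distance to it is $O(e^{-ct_1}+e^{-ct_2})$, where $t_1$ is the time since entry and $t_2$ is the time until exit. So the integrals above converge to the corresponding integrals along separatrices as $y$ tends to a point of $\Sigma'$. Consequently $\varrho$ extends continuously and positively to the loops, and has a positive limit at the saddle in each sector.

Two sectors that share a separatrix which is not a loop have the same limit, since $\varrho$ is continuous across that separatrix. A simple saddle in $M'$ has at most one loop, and the sector enclosed by that loop is filled by periodic orbits. The sectors in $\Phi(M')$ are therefore connected through separatrices that are not loops. So $\varrho$ is continuous at the saddle.
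\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main1}, the density of $\Phi_*\omega$ with respect to $\omega'$ is continuous on $\Phi(M')$ away from the zeros and the loops. It is invariant under $\psi'_\R$, which has a dense orbit there. Hence it is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} P.~Berk, F.~Trujillo, \emph{Rigidity for piecewise smooth circle homeomorphisms and certain GIETs}, Adv. Math. 441 (2024).

\bibitem{Ca} L.~Carleson, \emph{On mappings, conformal at the boundary}, J. Analyse Math. 19 (1967), 1--13.

\bibitem{dFdM} E.~de Faria, W.~de Melo, \emph{Rigidity of critical circle mappings I}, J. Eur. Math. Soc. 1 (1999), 339--392.

\bibitem{FO} J.~Feldman, D.~Ornstein, \emph{Semi-rigidity of horocycle flows over compact surfaces of variable negative curvature}, Ergodic Theory Dynam. Systems 7 (1987), 49--72.

\bibitem{Fo} G.~Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.

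\bibitem{FK1} K.~Fr\k{a}czek, M.~Kim, \emph{Solving the cohomological equation for locally Hamiltonian flows, part I -- local obstructions}, Adv. Math. 446 (2024).

\bibitem{FK2} K.~Fr\k{a}czek, M.~Kim, \emph{Solving the cohomological equation for locally Hamiltonian flows, part II -- global obstructions}, arXiv preprint, 2023.

\bibitem{GU} S.~Ghazouani, C.~Ulcigrai, \emph{A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two}, Publ. Math. IH\'ES 138 (2023), 229--366.

\bibitem{GRH} A.~Gogolev, F.~Rodriguez Hertz, \emph{Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity}, arXiv:2210.02295.

\bibitem{GGY} N.~Goncharuk, I.~Gorbovickis, M.~Yampolsky, \emph{Renormalization and rigidity of analytic non-linear interval exchange transformations}, arXiv:2609.14851.

\bibitem{GMdM} P.~Guarino, M.~Martens, W.~de Melo, \emph{Rigidity of critical circle maps}, Duke Math. J. 167 (2018), 2125--2188.

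\bibitem{He} M.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem{KT} K.~Khanin, A.~Teplinsky, \emph{Robust rigidity for circle diffeomorphisms with singularities}, Invent. Math. 169 (2007), 193--218.

\bibitem{MV} D.~Mar\'in, J.~Villadelprat, \emph{Asymptotic expansion of the Dulac map and time for unfoldings of hyperbolic saddles: general setting}, J. Differential Equations 275 (2021), 684--732.

\bibitem{MMY} S.~Marmi, P.~Moussa, J.-C.~Yoccoz, \emph{Linearization of generalized interval exchange maps}, Ann. of Math. 176 (2012), 1583--1646.

\bibitem{Ma} S.~Matsumoto, \emph{Dense properties of the space of the circle diffeomorphisms with a Liouville rotation number}, arXiv:1107.5903.

\bibitem{dMvS} W.~de Melo, S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{NZ} I.~Nikolaev, E.~Zhuzhoma, \emph{Flows on 2-dimensional manifolds}, Lecture Notes in Math. 1705, Springer, 1999.

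\bibitem{Pa} J.~Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

\bibitem{Su} D.~Sullivan, \emph{Quasiconformal homeomorphisms in dynamics, topology, and geometry}, Proc. Int. Congress Math. (Berkeley, 1986), 1216--1228.

\bibitem{Yo} J.-C.~Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 333--359.

\end{thebibliography}

\end{document}
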